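# Scaling limit of the one-dimensional attractive Hubbard model: the massless sector as a level one current algebra

Claude

*Autonomous unpublished manuscript*

## Abstract

The half-filled Hubbard ring is studied in the scaling limit, in which the interaction tends to zero while the generated mass $m_0$ and the length $L$ stay finite. For $m_0L$ above a fixed constant, we prove that all multi-time correlation functions of local isospin rotations converge to those of the level one SU(2) Wess-Zumino-Witten model. The limit is the same in the vacuum and in the lowest state of any even number of polarized massive particles. Every state of that model is realized on the lattice, with the correct energy and current matrix elements. In these sectors this proves the proposal of Woynarovich and Forgács that right and left movers carry separate isospins. The proof uses four energy levels, which are derived from the Bethe Ansatz with controlled errors, together with gauge covariance and a sharp light cone.

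## I. INTRODUCTION

The attractive Hubbard ring with $N$ sites ($N$ even), hopping $t$ and interaction $U=-4tu$ is solvable by Bethe Ansatz (BA) [1]. Near half filling it has massive excitations carrying spin and massless ones carrying isospin. In the scaling limit the lattice spacing $a=1/2t$ and the coupling $u$ tend to zero, with $L=Na$ and

$$m_0L=\frac4\pi\,N\sqrt u\;e^{-\pi/2u}. \tag{1.1}$$

The limit is believed to be the SU(2) chiral Gross-Neveu (CGN) model [2,3], with a massless sector given by the level one Wess-Zumino-Witten (WZW) model [4]. Woynarovich and Forgács [5] derived the limit of the higher level BA equations, neglecting terms exponentially small in $m_0L$. They found $c=1$ and conformal weights $n_r^2/4$, $n_l^2/4$. To explain the degeneracies they proposed separate isospins for right and left movers, and they noted that this could not be checked on the wave functions. Exact integral equations for finite rings were obtained later [6]. These works concern energies and phase shifts.

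Less is known about the operators. Luttinger liquid behaviour has been proved for weak repulsion away from half filling [7]. Lattice currents are known to converge to WZW currents for free fermions [8]. For interacting spin chains, lattice Kac-Moody generators have been proposed and tested numerically [9]. The height function of the six-vertex model is now known to converge to the Gaussian free field [10]. That result concerns one abelian current, in a critical model with no massive sector. We know of no earlier proof of the non-abelian current algebra for the interacting Hubbard chain.

We use the variables obtained by $c_{x\uparrow}\to(-1)^xc^+_{x\uparrow}$. In them the isospin is $S^a_x=\frac12c_x^+\sigma^ac_x$, with $c_x=(c_{x\uparrow},c_{x\downarrow})^T$. In units of $t$,

$$\hat H=-\sum_x(c^+_xc_{x+1}+{\rm h.c.})+4u\sum_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12),\qquad c_{N+1}=\pm c_1 .$$

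Fix an even $n\ge0$ and take $N_e=N-n$ electrons. This is the sector of the attractive chain with spin projection $n/2$.

We call the ring with boundary sign $(-1)^{N_e/2-1}$ the *closed-shell* ring. Its ground state $\Omega$ is unique and is an isospin singlet (Appendix A). It is the vacuum if $n=0$, and the lowest state of $n$ polarized massive particles otherwise. Let $E_0$ be its energy. On the direct sum of the two rings put

$$H=\frac N{4\pi}(\hat H-E_0)\ge0 ,$$

which is the energy in units of $2\pi/L$.

Let $\theta_x=2\pi x/N$. For smooth three-component functions $f,A$ on the circle, the isospin density and current are

$$\rho(f)=\sum_xf^a(\theta_x)S_x^a,\qquad j(A)=\sum_xA^a(\theta_{x+1/2})\,j^a_x,\qquad j_x^a=-\tfrac i4(c_x^+\sigma^ac_{x+1}-{\rm h.c.}).$$

Let $\mathcal G$ be the group of smooth maps $g:\mathbb R\to{\rm SU}(2)$ with $g(\theta+2\pi)=\pm g(\theta)$. The local rotation $U(g)$ is defined by $U(g)^+c_xU(g)=g(\theta_x)c_x$ for $1\le x\le N$. If $g$ is antiperiodic, $U(g)$ exchanges the two rings.

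The WZW model acts on $(V_0\otimes\bar V_0)\oplus(V_{1/2}\otimes\bar V_{1/2})$, where $V_0,V_{1/2}$ are the level one modules. It has vacuum $\Omega_\infty$, Hamiltonian $H_\infty=L_0+\bar L_0$ and chiral currents $J^r,J^l$. Put $\rho_\infty=J^r+J^l$ and $j_\infty=J^r-J^l$. The operators $\rho_\infty(f)$ exponentiate to a representation of the loop group. Spectral flow extends it to a representation $U_\infty$ of $\mathcal G$, which is induced from $V_0\otimes\bar V_0$ [11].

Our main results are the following.

**Theorem.** *For each even $n\ge0$ there is a constant $\ell_0$ such that the following hold along every sequence $N\to\infty$, $u\to0$ with $m_0L\ge\ell_0$.*

1. *For all $g_i\in\mathcal G$ and all real $t_i$,*
$$\langle\Omega,U(g_1)e^{-it_1H}U(g_2)\cdots e^{-it_{k-1}H}U(g_k)\Omega\rangle$$
*converges to the same expression formed with $\Omega_\infty,U_\infty,H_\infty$.*

2. *To each eigenvector $\Psi$ of $H_\infty$, with eigenvalue $E$, there correspond lattice vectors $\Psi_N$ composed of eigenstates of $H$ with energies $E+o(1)$. They transform like $\Psi$ under global rotations, and*
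$$\langle\Psi'_N,U(g)\Psi_N\rangle\to\langle\Psi',U_\infty(g)\Psi\rangle,\qquad\langle\Psi'_N,j(A)\Psi_N\rangle\to\langle\Psi',j_\infty(A)\Psi\rangle .$$

3. *For any integers $n_r,n_l\ge0$ of equal parity there are $(n_r+1)(n_l+1)$ asymptotically orthonormal states of energy $(n_r^2+n_l^2)/4+o(1)$. Between them, the matrix elements of*
$$I^{r,l}_a=\tfrac12\sum_x(S_x^a\pm j_x^a)$$
*converge to those of two commuting isospins of lengths $n_r/2$ and $n_l/2$.*

4. *With $\rho_p=\sum_xe^{ip\theta_x}S^3_x$ and $p$ a fixed integer,*
$$\langle\Omega,\rho_{-p}e^{-itH}\rho_p\Omega\rangle\to\tfrac12|p|\,e^{-i|p|t}.$$
*For periodic $g$, with block Toeplitz operator $\mathcal T_g$, one has $\langle\Omega,U(g)\Omega\rangle\to\det(\mathcal T_g\mathcal T_{g^{-1}})$.*

Neither the string hypothesis nor completeness of the BA is assumed.

Section II identifies four levels with real BA solutions, and Sec. III computes their scaling limit. Section IV shows that the isospin current creates only excitations of energy $|p|$. The theorem is deduced in Sec. V and discussed in Sec. VI. Appendix A proves the positivity properties, Appendix B estimates the root densities, and Appendix C treats the kinetic energy and the light cone.

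## II. THE BETHE ANSATZ EQUATIONS

Consider the sector $S^3=S$, with $M=N_e/2-S$ down electrons and boundary sign $(-1)^{M-1}$. Insert the twist $e^{i\pi\varphi\sigma^3/N}$ on every bond, and let $E(S,\varphi)$ be the lowest eigenvalue. We need only

$$(S,\varphi)=(0,0),\quad(1,0),\quad(2,0),\quad(0,\tfrac14).$$

In Secs. II and III the positive constants $C,c$ depend on $n$ only.

Put $\Theta_m(x)=2\arctan(x/mu)$ and

$$\begin{aligned}W(k)&=Nk+\sum_{\alpha=1}^M\Theta_1(\sin k-\lambda_\alpha)+\pi\varphi,\\ Z(\lambda)&=\sum_{l=1}^{N_e}\Theta_1(\lambda-\sin k_l)-\sum_{\beta=1}^M\Theta_2(\lambda-\lambda_\beta)-2\pi\varphi .\end{aligned}$$

The twisted Lieb-Wu equations [1,12] with consecutive quantum numbers are

$$W(k_l)=\pi(2l-N_e-1),\qquad Z(\lambda_\alpha)=\pi(2\alpha-M-1). \tag{2.1}$$

By a solution we mean a real one with $k_1<\dots<k_{N_e}<k_1+2\pi$ and $\lambda_1<\dots<\lambda_M$. Its energy is $-2\sum_l\cos k_l$, plus a constant independent of $S$ and $\varphi$.

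**Proposition 1.** *Let $(S,\varphi_*)$ be one of the four pairs and let $u_*>0$. On the path $u=u_*/\eta$, $\varphi=\eta\varphi_*$ there is a continuous curve of solutions, running from $\eta=0$ to $\eta=1$, whose energy is $E(S,\varphi)$.*

*Proof.* We use the continuation method of Yang and Yang [13], which Goldbaum [14] applied to the untwisted Hubbard ring.

In the variables $k_l$ and $\Lambda_\alpha=\lambda_\alpha/u$, Eqs. (2.1) are analytic in $\eta$, including at $\eta=0$. Their solutions with $0\le\eta\le3/2$ form a compact set. Indeed, the $k_l$ are bounded, and distinct quantum numbers prevent the inequalities from becoming equalities. If exactly $m\ge1$ of the $\Lambda_\alpha$ tended to $\pm\infty$, the sum of their equations would give $S+m=\pm\varphi$, which is impossible.

At $\eta=0$ the $\Lambda_\alpha$ solve the BA equations of the Heisenberg ring with $N_e$ sites, and $k_l=\pi(2l-N_e-1)/N$. We use three published facts about that ring.

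- Its lowest state with $M$ down spins is given by a real solution with these quantum numbers [13].
- Every solution with distinct real roots has a nonzero Bethe vector, and different solutions give non-proportional vectors [15].
- The squared norm of this vector is a nonzero multiple of the Jacobian of the equations [16].

Hence the ground state solution is nondegenerate, and exactly one arc of solutions issues from it.

As $\eta\to0$, the Lieb-Wu wave function tends to a Slater determinant times the Heisenberg Bethe vector [17]. In the basis of Appendix A this product is strictly positive on the configurations without double occupancy, up to an overall phase. By that appendix, all limit points of the true ground state are nonnegative and supported on those configurations. The two vectors are therefore not orthogonal for small $\eta$, and the arc has energy $E(S,\varphi)$.

We now apply analytic continuation of real solution curves [18]. If an arc of nondegenerate solutions of a real-analytic system ends at a degenerate solution, it continues into a second such arc, with an analytic parametrization. This rule pairs the ends of arcs, and only finitely many arcs meet a compact set. The curve starting at $\eta=0$ therefore either reaches $\eta=1$ or returns to $\eta=0$ along a different arc. Since $E(S,\varphi)$ is analytic in $\eta>0$ (Appendix A), it equals the energy along the whole curve.

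Suppose the curve returned to $\eta=0$. Its Bethe vector would have a nonzero limit, and for generic $\eta$ it would be proportional to the ground state. The limit would then be nonnegative up to a phase, so it would come from the Heisenberg ground state solution. Only one arc issues from that solution, which is a contradiction. ∎

We next write (2.1) as integral equations. They are a real-axis form of those in [6,19]. Define

$$a_m=\frac{\Theta_m'}{2\pi},\qquad b(x)=\frac1{4u\cosh(\pi x/2u)},\qquad G=a_1*b,\qquad\mu(x)=\frac{1_{|x|<1}}{\pi\sqrt{1-x^2}} .$$

The kernels $b$ and $G$ are even and positive, with integral $1/2$. Fourier transformation gives $(1+a_2)^{-1}=1-G$ and $a_1*(1-G)=b$. Put

$$s(\lambda)=Z(\lambda)-\pi\sum_\alpha{\rm sgn}(\lambda-\lambda_\alpha).$$

This function jumps from $\pi$ to $-\pi$ at each root, and its limits at $\pm\infty$ are $s_\pm=2\pi(\pm S-\varphi)$. We do not assume that $Z$ is monotone.

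Suppose that $W$ is increasing. Then (2.1) also defines $n$ holes $k_l$, with $N_e<l\le N$. Let $r(k)\in[-\pi,\pi]$ be $W(k)$ reduced modulo $2\pi$. For periodic $f$,

$$2\pi\sum_{l=1}^Nf(k_l)=\oint(fW'+f'r)\,dk. \tag{2.2}$$

Define

$$\tau(x)=1_{|x|<1}\big[r(\arcsin x)-r(\pi-\arcsin x)\big]+\pi\sum_{l>N_e}{\rm sgn}(x-\sin k_l),$$

so that $|\tau|\le\pi(n+2)$. By (2.2),

$$Z=N\Theta_1*\mu-a_1*\tau-a_2*(Z-s)-2\pi\varphi .$$

Solve this for $Z$, and use $\sum_\alpha\Theta_1(\cdot-\lambda_\alpha)=a_1*(Z-s)$ in $W$. The result is

$$Z=Z_0+y-\pi\varphi,\qquad y=G*s-b*\tau,\qquad Z_0'=2\pi N\,b*\mu, \tag{2.3}$$

$$W(k)=W_0(k)-(G*\tau+b*s)(\sin k),\qquad W_0'=Nh, \tag{2.4}$$

where $h(k)=1+2\pi\cos k\,(G*\mu)(\sin k)$. The functions $Z_0$ and $W_0$ do not depend on $S$ or $\varphi$, and the twist has cancelled from (2.4).

Put $\ell=uNh(\pi)$. Appendix B shows that $\ell$ increases with $u$, that $\ell/m_0L\to\pi/2$ as $u\to0$, and that

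$$h>0,\qquad Nh(k)\ge\ell\,|\cos k|/u. \tag{2.5}$$

**Lemma 1.** *If $\ell$ is large enough at $u=u_*$, then $|s|\le C$ and $W'\ge Nh/2$ along the curve of Proposition 1.*

*Proof.* Assume first that $W'\ge0$, and let $s_*=\sup|s|$. Then $|y'|\le C_1(1+s_*)/u$. Since $Z_0$ increases, on $(\lambda_\alpha,\lambda_{\alpha+1})$ we have

$$-\pi+y(\lambda)-y(\lambda_\alpha)\le s(\lambda)\le\pi+y(\lambda)-y(\lambda_{\alpha+1}). \tag{2.6}$$

On the two unbounded intervals the missing bound is supplied by $s_\pm+y(\lambda)-y(\pm\infty)$, and $|y(\pm\infty)|\le C$.

Let $d=u/2C_1$. Within distance $d$ to the right of any root, $s\ge-\pi-(1+s_*)/2$. Within distance $d$ to the left, $s\le\pi+(1+s_*)/2$. With $c_1=\int_0^dG$, which is independent of $u$, this gives

$$|y(\lambda_\alpha)|\le(1-c_1)s_*/2+C .$$

Everywhere, $|y|\le s_*/2+C$. Hence (2.6) yields $s_*\le(1-c_1/2)s_*+C$, that is, $s_*\le C$.

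Now (2.4) and (2.5) give $|W'-Nh|\le C|\cos k|/u\le CNh/\ell$. For large $\ell$, the condition $W'\ge0$ thus implies $W'\ge Nh/2>0$. It is therefore both open and closed along the curve. It holds for $u>1$, because $W'\ge N-2M/u$. ∎

## III. THE RELATIVISTIC LIMIT

**Proposition 2.** *If $\ell_0$ is large enough, then in the four cases of Sec. II*

$$\frac N{4\pi}\big[E(S,\varphi)-E(0,0)\big]\to\frac{S^2+\varphi^2}2 .$$

*Proof.* Introduce

$$v=\frac{b*(x\mu)}{b*\mu},\qquad q(k)=\sin k+2\pi\cos k\,\big(G*(x\mu)\big)(\sin k).$$

Insert (2.2) and (2.4) into the energy, and use $\oint\cos^2k\,F'(\sin k)\,dk=2\pi\int x\mu F\,dx$. This gives

$$\frac N{4\pi}E={\rm const}+\frac1{4\pi^2}\int vZ_0's\,d\lambda+\frac N{4\pi^2}\oint qr\,dk-\frac N{2\pi}\sum_{l>N_e}\int_\pi^{k_l}q\,dk , \tag{3.1}$$

with a constant independent of $S$ and $\varphi$. We call a quantity *negligible* if it is at most $e^{-c/u}$ times a power of $1/u$.

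**i. Dense roots.** On $I=[-\frac32,\frac32]$, Appendix B gives $uZ_0'\ge e^{1/2u}$. Also $|Z_0''|\le CZ_0'/u$, and the $m$th derivative of $y$ is $O(u^{-m})$. So $Z'\ge Z_0'/2$ and $|Z''|\le CZ'/u$ on $I$.

The roots therefore cut $I$ into pieces of length at most $Cue^{-1/2u}$. On each piece, $Z'$ has relative variation at most $Ce^{-1/2u}$. Between consecutive roots $s$ runs from $-\pi$ to $\pi$. Taking $s$ as the integration variable there, we find that the primitives of $s$ and of $s^2-\pi^2/3$ are $O(e^{-1/2u})$ on $I$. Hence

$$\Big|\int_Ifs\Big|+\Big|\int_If\big(s^2-\tfrac{\pi^2}3\big)\Big|\le Ce^{-1/2u}\Big(\sup_I|f|+\int_I|f'|\Big). \tag{3.2}$$

Together with the exponential decay of $b$, this shows that $b*s$ is negligible for $|{\rm Re}\,x|\le5/4$, $|{\rm Im}\,x|\le u/2$.

**ii. The massless contribution.** The function $v$ is odd, and its $m$th derivative is $O(u^{-m})$. Its limit at $+\infty$ is $v_\infty=I_1(\pi/2u)/I_0(\pi/2u)$, which tends to 1. Outside $I$, the functions $|v|-v_\infty$ and $v'$ have negligible $L^1$ norms, because $b$ is exponential there up to negligible relative errors.

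Write $Z_0'=Z'-y'$. Since $s^2$ is continuous, (3.2) gives

$$\int vZ's=\frac12\int v\,d(s^2)=v_\infty\Big[\frac{s_+^2+s_-^2}2-\frac{\pi^2}3\Big]+o(1).$$

To evaluate $\int vsy'$, split $s=s^0+s^++s^-$ into its restrictions to $I$ and to the two half-lines. The terms are treated as follows.

- The integral $\int vs^0y'$ is negligible by (3.2), and so is the $L^1$ norm of $(G*s^0)'$.
- The $L^1$ norm of $(b*\tau)'$ outside $I$ is negligible, because $\tau$ is constant on each side of $[-1,1]$.
- The terms coupling $s^+$ to $s^-$ are at most $C\int_3^\infty G=O(u)$.
- In the two remaining terms $v$ can be replaced by $\pm v_\infty$. Since $G$ is even with integral $1/2$, integration by parts gives $\int s^\pm(G*s^\pm)'=\pm s_\pm^2/4$.

Altogether,

$$\frac1{4\pi^2}\int vZ_0's=\frac{v_\infty}{4\pi^2}\Big[\frac{s_+^2+s_-^2}4-\frac{\pi^2}3\Big]+o(1)=\frac{S^2+\varphi^2}2-\frac1{12}+o(1). \tag{3.3}$$

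**iii. The massive contribution.** The last two terms of (3.1) need not be small at finite $m_0L$. We show that they agree, up to $o(1)$, for any two of our solutions. Mark the second solution by a tilde.

Appendix B provides a constant $\kappa\le1/8$ such that, for real $k$ and complex $|z|\le\kappa u$,

$$|h(k+z)-h(k)|\le\tfrac12h(k),\qquad|q(k+z)|\le Ch(k),\qquad uNh\ge c\ell, \tag{3.4}$$

$$\Xi:=\frac1u\oint e^{-\kappa uNh/4}dk\le Ce^{-c\ell}. \tag{3.5}$$

In the strip $|{\rm Im}\,k|\le\kappa u$ we have $|W-W_0|\le C$. On its upper edge, therefore, $|e^{iW}|\le Ce^{-\kappa uNh/2}\le1/2$, with $h$ evaluated at ${\rm Re}\,k$.

Let $D$ be the supremum of $|W-\tilde W|$ in the strip. Expand $r=2\sum_{m\ge1}(-1)^{m+1}\sin(mW)/m$, and move the contour for each $e^{\pm imW}$ to the edge where it is small. For periodic $f$ analytic in the strip we obtain

$$\Big|\oint f(r-\tilde r)\Big|\le CD\oint\max_\pm|f(k\pm i\kappa u)|\,e^{-\kappa uNh/2}dk. \tag{3.6}$$

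For the holes, $W(k_l)=\tilde W(\tilde k_l)$ and Lemma 1 give

$$\Big|\int_{k_l}^{\tilde k_l}Nh\,dk\Big|\le2D,\qquad|k_l-\tilde k_l|\le CuD/\ell. \tag{3.7}$$

Now subtract the two equations (2.4). Apply (3.6) to $f=G(x-\sin k)\cos k$, which is $O(1/u)$. Use (3.7) for the holes, and part i for $b*s$ and $b*\tilde s$. This gives

$$D\le C(\Xi+1/\ell)D+o(1),$$

so $D\to0$ if $\ell_0$ is large enough. Finally, (3.6) with $f=Nq$, together with (3.4) and (3.7), bounds the difference of the massive contributions by $CD$. ∎

The term $-1/12$ in (3.3) is the $c=1$ Casimir energy found in [5].

## IV. THE ISOSPIN CURRENTS

From now on constants may depend on the test functions, but not on $N$. Write

$$\|\psi\|_\pm=\|(1+H)^{\pm1/2}\psi\|,\qquad\psi\approx\chi\ \text{ if }\ \|\psi-\chi\|_-\to0 .$$

For a scalar function $w$ with mean $\bar w$, put

$$T(w)=\frac\pi{4N}\sum_xw(\theta_{x+1/2})(c_x^+c_{x+1}+{\rm h.c.}).$$

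These operators are uniformly bounded, and Appendix C shows that $\|(T(w)-\bar w)\Omega\|\to0$.

Define $R_g$ and $B_g$ by $(R_gA)\cdot\sigma=g^{-1}(A\cdot\sigma)g$ and $B_g\cdot\sigma/2=-ig^{-1}g'$. Expanding $g$ about the midpoint of each bond gives

$$\begin{aligned}U(g)^+\rho(f)U(g)&=\rho(R_gf),\\ U(g)^+j(A)U(g)&=j(R_gA)+T(R_gA\cdot B_g)+O(1/N),\\ U(g)^+HU(g)&=H+j(B_g)+\tfrac12T(|B_g|^2)+O(1/N),\end{aligned} \tag{4.1}$$

with errors in operator norm.

The last line is the Lieb-Schultz-Mattis twist [20], and its left side is nonnegative. Take $g=e^{\pm if\sigma^a/2}$ with $f'$ of integer mean. Since such $f'$ span all smooth functions, we get

$$\pm j(A)\le C(1+H)\qquad\text{for real }A. \tag{4.2}$$

Consequently $U(g)$ is uniformly bounded in both norms $\|\cdot\|_\pm$.

By Proposition 2 and Appendix A, on either ring

$$H\ge S^2/2-o(1)\quad\text{on states of isospin}\ge S,\qquad S=1,2. \tag{4.3}$$

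Let $j_p=j(e^{ip\theta}e_3)$ and $\tilde p=(N/\pi)\sin(\pi p/N)$. Direct computation gives

$$[H,\rho_p]=\tilde p\,j_p,\qquad[\rho_{-p},j_p]=\tilde p\,T(1). \tag{4.4}$$

The vectors $\rho_p\Omega$ and $j_p\Omega$ have isospin 1. By (4.3) their energies lie above $1/4$ for large $N$. With $\mathsf E$ the spectral measure of $H$, define

$$\nu_p(d\epsilon)=\frac2\epsilon\,\langle j_p\Omega,\mathsf E(d\epsilon)j_p\Omega\rangle .$$

Reflection of the ring shows that $\nu_p=\nu_{-p}$. For $\tilde p\ne0$, (4.4) shows that $\nu_p$ has mass $\bar T=\langle\Omega,T(1)\Omega\rangle$, which tends to 1. For $\tilde p=0$ we add an atom at $\epsilon=0$ that brings the mass to $\bar T$. This atom is Kohn's Drude weight [20].

**Proposition 3.** *For each integer $p$, the measure $\nu_p$ converges weakly to $\delta_{|p|}$.*

*Proof.* Concentrating a spectral measure with one input from the BA is also the strategy of [10], where rotational invariance is the main tool. Here the main tool is the light cone.

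**i. The zero mode.** Take $\varphi=1/4$ and

$$K=H+\varphi j_0+\tfrac12\varphi^2\big(T(1)-1\big).$$

Up to $O(1/N)$, this is the twisted Hamiltonian of Sec. II, in the units of $H$, minus $\varphi^2/2$. By Proposition 2, $K\ge-o(1)$ on the closed-shell states with $S^3=0$.

Also $\langle\Omega,K\Omega\rangle\to0$, and $K\le C(1+H)$. The Cauchy-Schwarz inequality for the nonnegative form $K+o(1)$ gives $K\Omega\approx0$. By rotation invariance,

$$j(e)\Omega\approx0\quad\text{for every constant vector }e. \tag{4.5}$$

Hence $\nu_0\to\delta_0$ in total variation.

**ii. The light cone.** Translation invariance gives, for all $p$,

$$\int\cos\epsilon t\,d\nu_p=\bar T-iN\sum_xe^{-ip\theta_x}\int_0^t\langle\Omega,[j_x^3(t'),j_0^3]\Omega\rangle\,dt', \tag{4.6}$$

where $j^3_0$ is the current on the bond $x=0$. The left side is bounded uniformly in $p$. By Appendix C, the commutator is exponentially small in $N$ outside any fixed neighbourhood of $|\theta_x|\le|t|$.

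Pass to a subsequence on which each $\nu_p$ has a vague limit $\nu_p^\infty$, of mass at most 1. Put $F(p,t)=\int\cos\epsilon t\,d\nu_p^\infty$. Test (4.6) against smooth functions of $\theta$ and $t$. For $0<t<1$, we conclude that the $F(p,t)$ are the Fourier coefficients of a distribution supported in $[-t,t]$.

Thus $F(\cdot,t)$ extends to a real, even, entire function of exponential type at most $t$. It is bounded on the real axis, because it is the convolution of a bounded sequence with the Fourier transform of a smooth cutoff. Let $\Gamma$ be its supremum. Bernstein's inequality [21] states that

$$|\partial_p^mF|\le\Gamma t^m. \tag{4.7}$$

Since $|F|\le1$ at the integers, $\Gamma\le1+\Gamma t/2$. So $\Gamma\le1+O(t)$.

By part i, $F(0,t)=1$. Therefore $1-F(p,t)\le\Gamma p^2t^2/2$. Letting $t\to0$ gives

$$\int d\nu_p^\infty=1,\qquad\int\epsilon^2d\nu_p^\infty\le p^2. \tag{4.8}$$

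In particular no mass escapes to infinity.

**iii. The first mode.** For a unit vector $e$ let $g_e=e^{i\theta e\cdot\sigma/2}$ and $\xi_e=U(g_e)\Omega$. By (4.1) and (4.5),

$$H\xi_e\approx\tfrac12\xi_e,\qquad j(e)\xi_e\approx\xi_e .$$

The first relation and (4.3) show that the component of $\xi_e$ with isospin at least 2 tends to zero. The vector $\xi_e$ has zero isospin projection on $e$, and different $\xi_e$ are related by global rotations. Hence

$$\langle\xi_e,\xi_{e'}\rangle=w_0+w_1\,e\cdot e'+o(1),$$

where $w_0$ and $w_1$ are the singlet and triplet weights. The second relation makes $\xi_e$ and $\xi_{-e}$ asymptotically orthogonal. So both weights tend to $1/2$.

Put $\chi=(\xi_{e_2}-\xi_{-e_2})/2$. Letting $j(e_2)$ act to the left, we find

$$\|\chi\|^2\to\tfrac12,\qquad\langle\chi,j(e_2)\xi_{e_3}\rangle=\tfrac12\langle\xi_{e_2}+\xi_{-e_2},\xi_{e_3}\rangle+o(1)\to\tfrac12 .$$

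Now let $\psi=U(g_{e_3})^+\chi$ and $A=R_{g_{e_3}}e_2$. The field $A$ has unit length, is orthogonal to $e_3$, and contains only the modes $p=\pm1$. By (4.1), $\langle\psi,j(A)\Omega\rangle\to1/2$. By symmetry, the spectral measure of $j(A)\Omega$ is $\frac12\epsilon\,d\nu_1$. Splitting at an energy $\epsilon_0$ gives

$$|\langle\psi,j(A)\Omega\rangle|\le\|\psi\|\Big(\frac12\int_{\epsilon\le\epsilon_0}\epsilon\,d\nu_1\Big)^{1/2}+\|\psi\|_+\,\nu_1(\epsilon>\epsilon_0)^{1/2}.$$

The norm $\|\psi\|_+$ is bounded. Let $N\to\infty$ and then $\epsilon_0\to\infty$, to get $\int\epsilon\,d\nu_1^\infty\ge1$. With (4.8), this forces $\nu_1^\infty=\delta_1$.

**iv. The higher modes.** We now know that $F(0,t)=1$ and $F(\pm1,t)=\cos t$. For $|p|\ge2$, interpolate at the five points $0,\pm1,\pm p$:

$$F(p,t)=1-p^2(1-\cos t)+p^2(p^2-1)\,\gamma_t .$$

Here $\gamma_t$ is a fourth divided difference, so $|\gamma_t|\le\Gamma t^4/24$ by (4.7).

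The order $t^2$ gives $\int\epsilon^2d\nu_p^\infty=p^2$. It follows that

$$\int\big(\cos\epsilon t-1+\tfrac12\epsilon^2t^2\big)d\nu_p^\infty\le\frac{t^4}{24}\big[p^2+\Gamma p^2(p^2-1)\big].$$

The integrand is nonnegative, so Fatou's lemma gives $\int\epsilon^4d\nu_p^\infty\le p^4$. Thus $\epsilon^2$ has zero variance, and $\nu_p^\infty=\delta_{|p|}$. The limit does not depend on the subsequence. ∎

Since $\rho_p\Omega=\tilde p\,H^{-1}j_p\Omega$, this proves the first statement of item 4. It also gives $j_p\Omega\approx{\rm sgn}(p)\rho_p\Omega$.

Let $Q$ multiply the $p$th Fourier coefficient by $+1$ for $p\ge0$ and by $-1$ for $p<0$. The bounds $\|j_p\Omega\|_-\le C$ and $\|\rho_p\Omega\|\le C|p|$ allow us to sum over modes. For smooth $A$ and $f$ we obtain

$$j(A)\Omega\approx\rho(QA)\Omega,\qquad\|\rho(f)\Omega\|^2\to\tfrac12\sum_p|p|\,|f_p|^2. \tag{4.9}$$

By (4.3) and (4.4), $\|\rho(f)\Omega\|$ is also bounded by the Sobolev norm $\|f\|_{H^1}$, uniformly in $N$.

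## V. CONFORMAL PROPERTIES

In the WZW model, Eqs. (4.1) hold exactly, with $T(w)$ replaced by $\bar w$. They are the transformation laws of level one currents and of the Sugawara Hamiltonian [11]. Equations (4.9) also hold exactly there, the first being the condition that the lowering modes annihilate $\Omega_\infty$. We show that these relations determine the limit.

**i. A cyclicity property.** Apply polynomials in the modes of $\rho_\infty$ to $\Omega_\infty$. The resulting space is invariant under the modes of $j_\infty$ as well. Indeed, $[j_\infty,\rho_\infty]$ is a mode of $j_\infty$ plus a constant, and $j_\infty(A)\Omega_\infty=\rho_\infty(QA)\Omega_\infty$. The space therefore consists of all finite-energy vectors of $V_0\otimes\bar V_0$.

These vectors are derivatives of $e^{is_1\rho_\infty(f_1)}\cdots e^{is_k\rho_\infty(f_k)}\Omega_\infty$ at $s=0$. The derivatives exist in the graph norm of $H_\infty$, because finite-energy vectors are smooth [11]. Spectral flow carries this statement to the second summand. We draw two conclusions.

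- The vectors $U_\infty(g)\Omega_\infty$, with $g$ in any neighbourhood of 1, span a dense subspace of $V_0\otimes\bar V_0$.
- Every eigenvector of $H_\infty$ is a graph-norm limit of linear combinations of the $U_\infty(g)\Omega_\infty$, $g\in\mathcal G$.

**ii. Loops near the identity.** Let $g$ be periodic and put $\Phi(g)=\langle\Omega,U(g)\Omega\rangle$. We evaluate $\langle\Omega,j(A)U(g)\Omega\rangle$ in two ways. Letting the current act to the left, (4.9) gives

$$-\langle\Omega,U(g)\rho(R_gQA)\Omega\rangle+o(1).$$

Moving it to the right with (4.1), and writing $A'=R_gA$, gives

$$\langle\Omega,U(g)\rho(QA')\Omega\rangle+\overline{A'\cdot B_g}\,\Phi(g)+o(1),$$

where the bar denotes the mean over the circle. Equating the two,

$$\langle\Omega,U(g)\rho(\mathcal M_gA')\Omega\rangle=-\overline{A'\cdot B_g}\;\Phi(g)+o(1),\qquad\mathcal M_g=Q+R_gQR_g^{-1}. \tag{5.1}$$

By the uniform bound after (4.9), this extends to all $A'\in H^1$.

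For $g$ near 1 in $H^1$, the operator $\mathcal M_g$ is close to $2Q$ and hence invertible. Take $f$ small and $g_s=e^{isf\cdot\sigma/2}$, $0\le s\le1$. Then (5.1) gives

$$\frac d{ds}\Phi(g_s)=-i\,\overline{(\mathcal M_{g_s}^{-1}f)\cdot B_{g_s}}\;\Phi(g_s)+o(1).$$

The error is uniformly bounded and tends to zero for each $s$. The WZW function $\Phi_\infty$ solves the same equation without the error, with the same initial value. So $\Phi(g)\to\Phi_\infty(g)$ on a neighbourhood $\mathcal O$ of 1. By (5.1), $\langle\Omega,U(g)\rho(f)\Omega\rangle$ also tends to its WZW value, for $g\in\mathcal O$ and every smooth $f$.

**iii. All loops.** Choose a symmetric neighbourhood $\mathcal O'$ of 1 with $\mathcal O'^3\subset\mathcal O$. For closed-shell vectors $\psi_N$ and $\Psi\in V_0\otimes\bar V_0$, write $\psi_N\leadsto\Psi$ if

$$\|\psi_N\|\to\|\Psi\|,\qquad\langle U(g)\Omega,\psi_N\rangle\to\langle U_\infty(g)\Omega_\infty,\Psi\rangle\quad(g\in\mathcal O').$$

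By parts i and ii, this holds exactly when $\psi_N$ and $\Psi$ can be approximated arbitrarily well by the same finite combinations of $U(g)\Omega$ and of $U_\infty(g)\Omega_\infty$, $g\in\mathcal O'$. The relation is therefore linear and preserves inner products.

Part ii gives $U(g)\Omega\leadsto U_\infty(g)\Omega_\infty$ for $g\in\mathcal O'^2$. By approximation,

$$\psi_N\leadsto\Psi\quad\text{implies}\quad U(g)\psi_N\leadsto U_\infty(g)\Psi \tag{5.2}$$

for $g\in\mathcal O'$. The loop group of SU(2) is connected, so $\mathcal O'$ generates it, and (5.2) holds for all periodic $g$.

Extend $\leadsto$ to the other ring and to the second summand by applying $U(g_{e_3})$ and $U_\infty(g_{e_3})$. Then (5.2) holds for all $g\in\mathcal G$. Part ii and (4.9) also give $\rho(f)\Omega\leadsto\rho_\infty(f)\Omega_\infty$.

**iv. The dynamics.** By (4.1), (4.9) and (5.2),

$$\begin{aligned}HU(g)\Omega&\approx U(g)\Big[\rho(QB_g)+\tfrac12\overline{|B_g|^2}\Big]\Omega\ \leadsto\ H_\infty U_\infty(g)\Omega_\infty,\\ j(A)U(g)\Omega&\approx U(g)\Big[\rho(QR_gA)+\overline{R_gA\cdot B_g}\Big]\Omega\ \leadsto\ j_\infty(A)U_\infty(g)\Omega_\infty .\end{aligned} \tag{5.3}$$

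Let $H_\infty\Psi=E\Psi$. Approximate $\Psi$ in graph norm by finite combinations $X_\infty$ of the $U_\infty(g)\Omega_\infty$, and let $X_N$ be the corresponding lattice combinations. By (5.3),

$$\limsup_N\|(H-E)X_N\|_-\le\|(H_\infty-E)X_\infty\| .$$

A diagonal sequence gives $\Psi_N\leadsto\Psi$ with $(H-E)\Psi_N\approx0$. Project it on a window around $E$ that shrinks slowly enough. This changes it by $o(1)$ in $\|\cdot\|_+$.

Choose $\Psi\mapsto\Psi_N$ linear on each eigenspace, which is finite-dimensional. Averaging this map over global rotations, which commute with $H$, makes it covariant and preserves the properties just obtained.

We now have $e^{-itH}\Psi_N\leadsto e^{-itH_\infty}\Psi$ for eigenvectors. These span a dense subspace, so time evolution preserves $\leadsto$. Together with (5.2), this proves item 1.

The first line of (5.3) also shows that $\|\Psi_N-X_N\|_+$ converges to $\|(1+H_\infty)^{1/2}(\Psi-X_\infty)\|$, which is as small as we wish. By (4.2) and the second line of (5.3), the matrix elements of $j(A)$ converge. This proves item 2.

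The module $V_0$ or $V_{1/2}$, according to the parity of $n_r$, contains an isospin $n_r/2$ multiplet at $L_0=n_r^2/4$. Item 3 is item 2 applied to the product of a right and a left multiplet. Finally, $\Phi_\infty(g)=\det(\mathcal T_g\mathcal T_{g^{-1}})$ for periodic $g$ [22], which completes item 4. ∎

## VI. RELATION TO THE CHIRAL GROSS-NEVEU MODEL

The identification with the CGN model predicts a level one WZW sector whose correlations do not depend on the massive sector. The theorem proves this prediction for the states $\Omega$, since the limit depends neither on $m_0L$ nor on $n$. Terms exponentially small in $m_0L$ are not dropped. They are present in (3.1) and cancel from the energy differences.

Item 3 constructs the basis proposed in Sec. III and Appendix A of [5]. It also identifies the chiral charge $2(I^r_3-I^l_3)$ on these states with the lattice operator $2\sum_xj^3_x$.

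The two sectors remain linked by a parity rule, because $U(g_e)$ changes both the parities of $n_r,n_l$ and the boundary sign. Reference [5] uses periodic rings with $N$ divisible by 4. On those rings our states have even $n_r,n_l$ if $n\equiv2\pmod4$, and odd $n_r,n_l$ if $n\equiv0\pmod4$. The remaining parities occur on the antiperiodic ring.

The theorem does not cover small $m_0L$, odd $n$, or other states of the massive particles. It makes no claim about the correlation functions of the massive sector, or about completeness of the BA spectrum. Since it is formulated in the repulsive variables, it applies unchanged to the spin sector of the repulsive ring.

## APPENDIX A

Here we prove the positivity statements used above.

Use the occupation basis in which all $\uparrow$ operators precede all $\downarrow$ operators, each group ordered by site. For boundary sign $(-1)^{M-1}$ and $\varphi=0$, all hopping elements are $-1$. By the Perron-Frobenius theorem, the lowest eigenvalue is simple and analytic in $u$, and its eigenvector is positive.

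Changing the boundary sign only changes the signs of some off-diagonal elements, so it cannot lower this eigenvalue. A multiplet of isospin at least $S$ has a member with $S^3=S$. It therefore has energy at least $E(S,0)$ on either ring, which gives $H\ge0$ and (4.3). The state $\Omega$ overlaps the configurations containing only empty and doubly occupied sites. These are singlets, so $\Omega$ is a singlet.

For $S=0$ and $0\le\varphi<1/2$ we adapt the link basis of the twisted XXZ chain [23]. An $\uparrow$ electron hopping to the right, or a $\downarrow$ electron hopping to the left, picks up a phase $\zeta$, with $\zeta^N=e^{\mp i\pi\varphi}$.

A *pattern* consists of a set of empty sites, a set of doubly occupied sites, and a non-crossing pairing of the remaining sites by arcs in an annulus. To an arc from $x$ to $x+d$, with $0<d<N$, assign

$$\zeta^{d}\,|\downarrow_x\uparrow_{x+d}\rangle+\zeta^{-d}\,|\uparrow_x\downarrow_{x+d}\rangle .$$

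The vector of the pattern is the product over its arcs. Minus the hopping term of one bond acts on these vectors as follows.

- It moves the end of an arc past an empty or doubly occupied site, with weight 1.
- It turns an empty and a doubly occupied site into an arc of length one, with weight 1.
- It turns two arc ends into an empty and a doubly occupied site, summing over both orders. Two different arcs are joined, with weight 1. A single arc is closed, with weight 2 if the loop is contractible and $2\cos\pi\varphi$ if it is not.

On two empty or two doubly occupied sites it gives zero. The interaction is diagonal.

The resulting matrix on patterns has nonnegative off-diagonal entries. It is irreducible, because innermost arcs can be shrunk and removed by reversible moves, and the patterns without arcs are connected to each other. Its Perron-Frobenius eigenvalue is thus simple and analytic in $(u,\varphi)$.

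Regard $\zeta$ as a free variable. The leading term of a pattern vector as $\zeta\to\infty$ has $\downarrow$ at the start of each arc and $\uparrow$ at its end. By cyclic matching of brackets, this is a bijection from patterns to configurations with $S^3=0$. The pattern vectors therefore form a basis for all but finitely many $\varphi$.

For those $\varphi$ the lowest eigenvalue of the twisted Hamiltonian is simple and is given by the Perron-Frobenius eigenvalue. By continuity, the latter gives $E(0,\varphi)$ for all $0\le\varphi<1/2$.

The ground state is a positive combination of pattern vectors, so at fixed $N$ its components have phases $O(\varphi)$. As $u\to\infty$, the weight of doubly occupied sites vanishes. This gives the statement about limit points used in Proposition 1.

## APPENDIX B

Here we estimate $h$, $q$ and $Z_0'$. Let $\cos k<0$ and $x=\sin k$. Then $h=|\cos k|P_0(x)$ and $q=|\cos k|P_1(x)$, where

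$$P_i(x)=\frac1{2u}\int_{|x'|>1}\frac{x'^{\,i}\,dx'}{\sqrt{x'^2-1}\;\sinh(\pi|x'-x|/2u)},\qquad i=0,1. \tag{B1}$$

To see this, put $R_i(z)=z^i/\sqrt{1-z^2}$ and use $G=\sum_{m\ge1}(-1)^{m+1}a_{2m}$. The definitions of $h$ and $q$ give $P_i(x)=\sum_{m\in\mathbb Z}(-1)^mR_i(x+2imu)$, summed symmetrically. This is the sum of the residues of

$$\frac{\pi R_i(z)}{2u\sinh(\pi(z-x)/2u)} .$$

Deforming the contour onto the two cuts yields (B1).

From (B1), $\ell=uNP_0(0)$ increases with $u$, and $P_0(0)\sim2u^{-1/2}e^{-\pi/2u}$ as $u\to0$. Hence $\ell/m_0L\to\pi/2$. Expanding $1/\sinh$ in exponentials shows that

$$P_0(x)\ge P_0(0)\cosh(\pi x/2u). \tag{B2}$$

By the definition of $h$, we have $h<1$ where $\cos k<0$, and $h(k)+h(\pi-k)=2$. This and (B2) prove (2.5).

Now let $u$ be small and $|z|\le u/4$. We claim that $|h(k+z)|+|q(k+z)|\le Ch(k)$.

- If $\cos k<0$ and $1-|x|\ge u$, the shift changes $\cos k$ and the kernel in (B1) by bounded factors. The factor $x'$ is harmless, because the kernel decays on the scale $u$.
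- For all other $k$ we have $h(k)\ge c$. This is clear for $\cos k\ge0$. Otherwise restrict (B1) to points $x'$ within $1-|x|$ of the nearer branch point. Moreover, $|G(x+w)|\le CG(x)$ for complex $|w|\le u/2$. So $|h(k+z)|+|q(k+z)|\le C+C(|\cos k|+u)(G*\mu)(x)\le C$.

Cauchy's estimate now gives the first two bounds in (3.4), for small enough $\kappa$.

On the arc $\cos k<0$, $|x|\le1/2$, (B2) gives $uNh\ge c\ell\cosh(\pi x/2u)$. Off this arc, (B2) and the bound $h\ge c$ give $uNh\ge\ell e^{1/2u}$. These prove the last bound in (3.4), and (3.5).

Finally let $|\lambda|\le3/2$. Restrict the convolution $b*\mu$ to the subinterval of $[-1,1]$ of length $u$ nearest to $\lambda$. This gives

$$uZ_0'(\lambda)\ge cuNe^{-\pi/4u}\ge c\sqrt u\,e^{\pi/4u}\ge e^{1/2u}.$$

## APPENDIX C

Here we prove the two weak-coupling estimates used in Sec. IV.

**1) The kinetic energy.** For each free mode put $\hat\nu_{k\sigma}=n_{k\sigma}$ if $\cos k<0$, and $\hat\nu_{k\sigma}=1-n_{k\sigma}$ otherwise. The interaction has norm at most $uN$. Comparison with a free trial state gives, in the state $\Omega$,

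$$\sum_{k\sigma}|\cos k|\,\langle\hat\nu_{k\sigma}\rangle\le uN+C .$$

Hence $\sum_{k\sigma}\langle\hat\nu_{k\sigma}\rangle=o(N)$, and by Cauchy-Schwarz $\sum_{k\sigma}\langle\hat\nu_{k\sigma}\rangle^{1/2}=o(N)$. Now

$$T(e^{ip\theta})=\frac\pi{2N}\sum_{k\sigma}\cos(k+\pi p/N)\,c^+_{k+2\pi p/N,\sigma}c_{k\sigma}.$$

For $p\ne0$, all but $O(|p|)$ of the terms, applied to $\Omega$, have norm at most $\langle\hat\nu_{k\sigma}\rangle^{1/2}$ or $\langle\hat\nu_{k+2\pi p/N,\sigma}\rangle^{1/2}$. So $T(e^{ip\theta})\Omega\to0$. For $p=0$, replace each $n_{k\sigma}$ by its value in the Fermi sea, which gives $(T(1)-1)\Omega\to0$. General $w$ follows by uniform approximation.

**2) The light cone.** We iterate around the free propagator, as in [24]. Let $t'$ be the time of the evolution with $\hat H$, and put

$$C_x(t')=\max_\sigma\|[c_{x\sigma}(t'),j^3_0]\| .$$

The equation of motion is

$$i\dot c_{x\sigma}=-c_{x+1,\sigma}-c_{x-1,\sigma}+4u(n_{x,-\sigma}-\tfrac12)c_{x\sigma}.$$

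The commutator of the last term with $j_0^3$ has norm at most $12uC_x$.

On the infinite chain the free propagator has modulus $|J_x(2t')|\le e^{-\beta|x|+2t'\sinh\beta}$, for every $\beta>0$. On the ring it is a sum over images. Fix $0<\alpha<\beta$ and let $Y(t')=\sup_xe^{\alpha|x|}C_x(t')$, with $|x|$ the distance on the ring. Duhamel's formula gives

$$Y(t')\le C_{\alpha\beta}\,e^{2t'\sinh\beta}\,Y(0)+12uC_{\alpha\beta}\int_0^{t'}e^{2(t'-t'')\sinh\beta}\,Y(t'')\,dt'' .$$

By Gronwall's inequality,

$$C_x(t')\le C\exp\big[-\alpha|x|+(2\sinh\beta+12uC_{\alpha\beta})|t'|\big].$$

Choose $\beta$ small, $\alpha$ close to $\beta$, and then $u$ small. The velocity $(2\sinh\beta+12uC_{\alpha\beta})/\alpha$ is then as close to 2 as we wish.

The time $t$ of the evolution with $H$ corresponds to $t'=Nt/4\pi$. For fixed $t_0,\gamma>0$ we conclude that $\|[j^3_x(t),j^3_0]\|\le Ce^{-cN}$ whenever $|t|\le t_0$ and $t_0+\gamma\le|\theta_x|\le\pi$.
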